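\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\nc}{\newcommand}
\nc{\CC}{\mathbb C}\nc{\ZZ}{\mathbb Z}\nc{\QQ}{\mathbb Q}\nc{\PP}{\mathbb P}
\nc{\bE}{\mathbb E}\nc{\bM}{\mathbb M}
\nc{\fg}{\mathfrak g}\nc{\fb}{\mathfrak b}\nc{\fh}{\mathfrak h}\nc{\fn}{\mathfrak n}
\nc{\hh}{\widehat{\mathfrak h}}
\nc{\cI}{\mathcal I}\nc{\hI}{\widehat{\mathcal I}}
\nc{\bI}{\mathbf I}\nc{\bN}{\mathbf N}\nc{\bR}{\mathbf R}\nc{\bL}{\mathbf L}
\nc{\cO}{\mathcal O}\nc{\cK}{\mathcal K}\nc{\oK}{\overline{\mathcal K}}
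\nc{\cR}{\mathcal R}\nc{\cW}{\mathcal W}\nc{\cF}{\mathcal F}
\nc{\cH}{\mathcal H}\nc{\cA}{\mathcal A}\nc{\cN}{\mathcal N}
\nc{\se}{\mathsf e}\nc{\ssf}{\mathsf f}
\nc{\la}{\lambda}\nc{\al}{\alpha}\nc{\be}{\beta}\nc{\ga}{\gamma}\nc{\ve}{\varepsilon}
\nc{\bra}{\langle}\nc{\ket}{\rangle}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sym}{Sym}

\title{A Borel--Weil theorem for arc spaces and Macdonald positivity in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We realize the two-parameter Macdonald polynomials of an arbitrary simple Lie algebra through characters of current algebra modules. We show that the sections of a dominant line bundle on the arc space of the Grothendieck resolution form a free module over the functions on the arc space of the Cartan subalgebra. The character of the fiber is the Macdonald polynomial times an explicit product. This gives a positivity theorem in every type. Its coefficients specialize to Lusztig's analogues of weight multiplicities at $q=0$, to the multiplicities in local Weyl modules at $t=0$, and to the multiplicities in irreducible modules of critical level at $t=q$. We prove parallel results for the Iwahori algebra and the nonsymmetric polynomials.
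\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The purpose of this paper is to construct, for every simple Lie algebra $\fg$, modules whose characters are given by the Macdonald polynomials with both parameters $q,t$ generic. Such modules are known when one parameter vanishes. For $q=0$ they are spaces of sections of line bundles on the Springer resolution \cite{Bry,Br}. For $t=0$ they are the local Weyl modules of the current algebra \cite{CI}. In the nonsymmetric case at $t=0$ they are the proper standard modules of the Iwahori algebra, by a theorem of Feigin, Khoroshkin, Makedonskyi and Orr \cite{FKMO}, which was the starting point of this work.

For generic parameters, type $A$ has Haiman's positivity theorem \cite{H}. Braverman, Finkelberg and Shiraishi \cite{BFS} obtained the Macdonald polynomials of type $A$ as Euler characteristics on Laumon spaces and conjectured an extension to other types. Kato, Khoroshkin and Makedonskyi \cite{KKM} obtained the polynomials of dominant weight as Euler characteristics of complexes over a Lie superalgebra, and replaced the complexes by modules for $\mathfrak{sl}_2$. Euler characteristics and supercharacters carry signs, and we know of no earlier two-parameter positivity theorem for the expansion in Weyl characters in general type.

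We now state the results. Let $G$ be the simply connected group of $\fg$, with Borel subgroup $B$, root system $\Delta$ and weight lattice $P$. The arc space of the Grothendieck resolution $\widetilde\fg=G\times^B\fb$ is
\[
\widetilde\fg[[z]]=G[[z]]\times^{B[[z]]}\fb[[z]].
\]
It maps to $G/B$ by evaluation at $z=0$, and it maps to $\fh[[z]]$. For a dominant weight $\la$ we put
\[
\bM_\la=H^0\bigl(\widetilde\fg[[z]],\cO(\la)\bigr),\qquad \cR=\CC\bigl[\fh[[z]]\bigr].
\]
Then $\bM_\la$ has commuting actions of $G[[z]]$ and $\cR$. In its character, $q$ records the loop rotation and $t$ records the dilation of $\fb[[z]]$. Let $P_\la(x,q,t)$ be the symmetric Macdonald polynomial, and let $(a;q)_\infty=\prod_{k\ge0}(1-aq^k)$.

\begin{theoremA}[Theorem \ref{BW}]\label{A}
The $\cR$-module $\bM_\la$ is free, and the character of its fiber $\bM_\la\otimes_\cR\CC$ at the origin is
\begin{equation}\label{Hla}
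\cH_\la(x,q,t)=\prod_{\al\in\Delta_+}
\frac{(q^{\bra\la,\al^\vee\ket}t^{\bra\rho,\al^\vee\ket+1};q)_\infty}
{(q^{\bra\la,\al^\vee\ket}t^{\bra\rho,\al^\vee\ket};q)_\infty}\cdot
\frac{P_\la(x,q,t)}{\prod_{\al\in\Delta}(tx^\al;q)_\infty}.
\end{equation}
\end{theoremA}

Define the \emph{Kostka series} of $\fg$ by the expansion $\cH_\la=\sum_{\mu}K_{\mu\la}(q,t)\chi_\mu$ in Weyl characters.

\begin{theoremA}[Corollary \ref{Pos}]\label{B}
For every simple $\fg$ and all dominant $\la,\mu$ one has
\[
K_{\mu\la}(q,t)\in\ZZ_{\ge0}[t][[q]].
\]
The polynomial $K_{\mu\la}(0,t)$ is Lusztig's analogue of weight multiplicity. The series $K_{\mu\la}(q,0)$ and $K_{\mu\la}(q,q)$ are the graded multiplicities of $\chi_\mu$ in the local Weyl module and in the irreducible module of critical level with highest weight $\la$, respectively.
\end{theoremA}

Both theorems are deduced from a statement about the Iwahori group and the nonsymmetric polynomials $E_\la(x,q,t)$.

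\begin{theoremA}[Theorem \ref{Main}, Corollary \ref{Nonsym}]\label{C}
For every $\la\in P$ there is a bigraded module $\bE_\la$ of the Iwahori group, free over $\cR$, such that
\begin{equation}\label{Ela}
\ch(\bE_\la\otimes_\cR\CC)=
\frac{c_\la(q,t)\,E_\la(x,q,t)}{\prod_{\al\in\Delta_+}(tx^\al;q)_\infty(qtx^{-\al};q)_\infty},
\end{equation}
where $c_\la$ is the explicit product \eqref{c}. In particular, this series has nonnegative coefficients. The part of $\bE_\la$ of $t$-degree zero is dual to the proper standard module $\overline\Delta_\la$ of \cite{FKMO}.
\end{theoremA}

We work with the untwisted affine root system and one parameter $t$. In type $A$ the series $K_{\mu\la}$ are different from Macdonald's $(q,t)$-Kostka polynomials, and Haiman's theorem is neither used nor reproved. For $\la=0$ the series \eqref{Hla} is the character of the functions on the arc space of the nilpotent cone, known from the work of Eisenbud and Frenkel \cite{EF}. Up to a factor independent of $x$, the series $\cH_\la$ occurs in physics as the wave function of the Macdonald index \cite{GRRY}. Theorem \ref{A} may also be compared with the chiral Borel--Weil--Bott theorem of Arakawa and Malikov \cite{AM}, which concerns the characters at $t=q$.

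The higher cohomology of $\cO(\la)$ on the arc space does not vanish, even for $\la=0$, so Theorem \ref{A} is not an Euler characteristic computation there. We instead consider spaces of rational functions on the Iwahori algebra whose poles are bounded in terms of a real weight, and we move this weight along a ray from the origin to infinity. Both ends of the ray can be computed. At each wall the space grows by a module of the same kind that is already known by induction.

The idea of such a deformation comes from the wall crossing for signature characters and Hodge filtrations \cite{Y,DV}, although we use no Hodge theory. Our reflection functors are those of Riche and Bezrukavnikov \cite{Ri,BR}; a Koszul dual form of them was applied to Macdonald polynomials in \cite{KKM}. The behavior on a wall in Section \ref{SecE} is modeled on restricted Verma modules \cite{AF}.

The plan of the paper is the following. Section \ref{SecPre} fixes the notation. In Section \ref{SecPos} we treat real weights of positive level. In Section \ref{SecZero} we let the level tend to zero and obtain the polynomials $E_\la$. In Section \ref{SecE} we adjoin the ring $\cR$ and prove Theorem \ref{C}. Theorems \ref{A} and \ref{B} are proved in Section \ref{SecSym}.

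\section{Iwahori algebra and Macdonald polynomials}\label{SecPre}

In this section we fix conventions and recall the two facts about Macdonald polynomials that we need.

\subsection{Affine roots}
Let $n$ be the rank of $\fg$, let $\fb=\fh\oplus\fn$ have the roots $\Delta_+$, and let $T$, $W$, $Q$, $Q^\vee$, $\rho$ have the usual meaning. The Iwahori algebra is $\cI=\fb\oplus z\fg[[z]]$. Let $\bI$ be its group and $\bN$ the pro-unipotent radical of $\bI$. We add the loop rotation $\partial=z\frac d{dz}$ and put
\[
\widehat\bI=\mathbb G_m\ltimes\bI,\qquad \hI=\CC\partial\oplus\cI,\qquad \hh=\CC\partial\oplus\fh,\qquad S=\CC[\hh].
\]
We regard $\hI$ as an affine scheme whose coordinate ring is a polynomial ring in countably many variables.

Let $\Delta^a_+$ be the set of roots of $\hI$, with root spaces $\fg_\be$ and simple roots $\al_0,\dots,\al_n$. Real roots are written $\be=\bar\be+r\delta$ with $\bar\be\in\Delta$. Through the projection $\hI\to\hh$, \emph{every root is also an invariant linear function on $\hI$}. Thus $S\subset\CC[\hI]$ and $\cI=\{\delta=0\}$.

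Let $Q^a_+$ be the monoid generated by $\Delta^a_+$. On $P\oplus\ZZ\delta$ we write $\nu\le\nu'$ if $\nu'-\nu\in Q^a_+$. The affine Weyl group $W^a$ acts on this lattice by $s_\be\nu=\nu-\bra\bar\nu,\bar\be^\vee\ket\be$, where $\bar\nu$ is the component of $\nu$ in $P$. It acts on $P_{\mathbb R}=P\otimes\mathbb R$ through $W$. Put $\Inv(w)=\{\be\in\Delta^a_+: w\be<0\}$. For $\xi\in Q^\vee$ let $\tau_\xi\in W^a$ be given by $\tau_\xi\nu=\nu-\bra\bar\nu,\xi\ket\delta$. Then
\begin{equation}\label{invtau}
\#\{\be\in\Inv(\tau_\xi):\bar\be=\ga\}=\max(0,\bra\ga,\xi\ket)\qquad(\ga\in\Delta).
\end{equation}

For $\Sigma\subset\Delta^a_+$ with complement $\Sigma^c$, put
\[
\bN_\Sigma=\exp\prod_{\be\in\Sigma}\fg_\be,\qquad \hI^\Sigma=\hh\oplus\prod_{\be\in\Sigma^c}\fg_\be,\qquad \cI^\Sigma=\hI^\Sigma\cap\cI.
\]
Multiplication identifies $\bN_\Sigma\times\bN_{\Sigma^c}$ with $\bN$.

\begin{lem}\label{conj}
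The map $\bN_\Sigma\times\hI^\Sigma\to\hI$, $(g,y)\mapsto\Ad_gy$, is an isomorphism after inverting all $\be\in\Sigma$. The same holds inside any subalgebra that is a product of $\hh$ and root spaces.
\end{lem}
\begin{proof}
The $\be$-component of $\Ad_{\exp u}y$ is $-\be(y)u_\be$ for $\be\in\Sigma$ and $y_\be$ for $\be\notin\Sigma$, up to a polynomial in components of smaller height.
\end{proof}

\subsection{Modules and characters}
Unless another ring or group is named, a \emph{module} is a graded $\CC[\hI]$-module with a compatible rational action of $\widehat\bI$ preserving the grading. Linear functions have degree $1$. A vector has \emph{weight} $\nu\in P\oplus\ZZ\delta$ if $\mathbb G_m\times T$ acts on it by $-\nu$. With this sign a coordinate on $\fg_\be$ has weight $\be$, and $H^0(G/B,\cO(\la))$ has character $\chi_\la$.

Let $M_\nu$ be the weight space of $M$ and $M_{\nu,k}$ its part of degree $k$. We put
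\[
\ch M=\sum_{\nu,k}\dim M_{\nu,k}\,x^\nu t^k,\qquad q=x^\delta.
\]
We write $t^kx^\nu M$ for $M$ with degrees shifted by $k$ and weights shifted by $\nu$. One has $\ch\cR=(t;q)_\infty^{-n}$ and
\begin{equation}\label{chI}
(1-t)\ch\CC[\hI]=\ch\CC[\cI]=\frac{\ch\cR}{\prod_{\al\in\Delta_+}(tx^\al;q)_\infty(qtx^{-\al};q)_\infty}.
\end{equation}
Finally, $\Ind$ denotes induction from $\bI$ to $G[[z]]$. Its derived functors $\bR^k\Ind$ are cohomology groups on $G/B$.

\subsection{Macdonald polynomials}
For $0\le i\le n$ and $m\in\ZZ$ define operators on $\QQ(q,t)[P]$ by
\[
T_{i,m}=\frac{(1-t)x^{m\al_i}}{1-x^{-\al_i}}+\frac{1-tx^{\al_i}}{1-x^{\al_i}}\,s_i.
\]
The $T_i=T_{i,-1}$ are the Demazure--Lusztig operators. Let $T_w$ be their product along a reduced word for $w$. The Hecke symmetrizer is
\[
\Sym_t(f)=\sum_{w\in W}T_wf=\sum_{w\in W}w\Bigl(f\prod_{\al\in\Delta_+}\frac{1-tx^{-\al}}{1-x^{-\al}}\Bigr),
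\]
and $\Sym_tT_i=t\Sym_t$ for $i\ne0$. The $P_\la$ are the monic symmetric orthogonal polynomials for the weight $\prod_{\al\in\Delta}(x^\al;q)_\infty/(tx^\al;q)_\infty$. The $E_\la$ are their nonsymmetric versions, normalized as in \cite{FKMO}. We use the following facts (see \cite{Ch} and \cite[\S\S5.2, 5.7]{M}).

\begin{itemize}
\item[(M1)] The $E_\la$ form a basis of $\QQ(q,t)[P]$, and the coefficient of $x^\la$ in $E_\la$ is $1$. For dominant $\xi\in Q^\vee$, the polynomial $E_\la$ is an eigenvector of $T_{\tau_\xi}$ with eigenvalue in $q^{-\bra\la,\xi\ket}t^{\ZZ}$.
\item[(M2)] For dominant $\la$ one has $\Sym_tE_\la=W_\la(t)P_\la$, where
\[
W_\la(t)=\prod_{\al\in\Delta_+,\ \bra\la,\al^\vee\ket=0}\frac{1-t^{\bra\rho,\al^\vee\ket+1}}{1-t^{\bra\rho,\al^\vee\ket}}.
\]
\end{itemize}

\section{Lattices of positive level}\label{SecPos}

In this section we attach a module to each generic real weight of positive level and determine how it changes across a wall.

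\subsection{Functions with bounded poles}
Let $\cK$ be $\CC[\hI]$ with all real roots inverted. Let $\val_\be$ be the order of vanishing along the hyperplane $\be=0$ of $\hI$. Let $\kappa:\bN\times\hh\to\hI$ be the action map.

\begin{dfn}
Let $\mathbf m=(m_\be)$ be a function on positive real roots with values in $\ZZ_{\ge0}\cup\{\infty\}$. We define the module
\[
M(\mathbf m)=\{f\in\cK:\ \kappa^*f\text{ is regular and }\val_\be f\ge-m_\be\text{ for all }\be\}.
\]
\end{dfn}

Thus $M(0)=\CC[\hI]$. Each condition is imposed at a height one prime of $S$, so $M(\mathbf m)$ is the intersection of its localizations at these primes. These localizations differ from those of $\CC[\hI]$ only at the primes $(\be)$ with $m_\be>0$.

\begin{lem}\label{basic}
\begin{enumerate}
\item[(a)] $M(\mathbf m)_\nu$ is a finitely generated $S$-module. It vanishes unless $\nu\ge0$, and it depends only on the $m_\be$ with $\be\le\nu$.
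\item[(b)] Let $\Sigma$ be a set of positive real roots such that $\bN_\Sigma$ and $\bN_{\Sigma^c}$ are subgroups. If $\mathbf m$ is $\infty$ on $\Sigma$ and $0$ elsewhere, then $M(\mathbf m)=\CC[\bN_\Sigma\times\hI^\Sigma]$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $\kappa^*$ embeds $M(\mathbf m)_\nu$ in $\CC[\bN]_\nu\otimes S$. By the proof of Lemma \ref{conj}, elements of the latter space are functions on $\hI$ whose denominators involve only roots $\be\le\nu$. This proves (a).

For (b), factor $\kappa$ as $\bN_\Sigma\times\bN_{\Sigma^c}\times\hh\to\bN_\Sigma\times\hI^\Sigma\to\hI$. The first map is an isomorphism at the primes $(\be)$ with $\be\in\Sigma$. The second is an isomorphism at all other height one primes.
\end{proof}

\subsection{Reflection functors}
Fix $i\in\{0,\dots,n\}$ and put $\al=\al_i$. Let $\mathbf P\supset\widehat\bI$ be the corresponding minimal parahoric group, with Lie algebra $\mathfrak p=\mathfrak{sl}_2\oplus\mathfrak r$, where $\mathfrak r$ is the radical. Let $o$ be the base point of $\PP^1=\mathbf P/\widehat\bI$. Modules are the same as graded $\mathbf P$-equivariant quasi-coherent sheaves on
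\[
X=\mathbf P\times^{\widehat\bI}\hI\simeq\widetilde{\mathfrak{sl}}_2\times\mathfrak r.
\]
Let $Z$ be the component of $X\times_{\mathfrak p}X$ other than the diagonal, with projections $\pi,\pi'$. The diagram $X\leftarrow Z\to X$ is the Atiyah flop multiplied by $\mathfrak r$. Both maps blow up $\PP^1\times\mathfrak r$, and they have a common exceptional divisor $D'$. Let $D\subset Z$ be the preimage of the diagonal of $\PP^1\times\PP^1$. The divisor of $\al$ on $Z$ is $D+D'$. Following \cite{Ri,BR}, we put
\[
\Phi_{m}M=\Phi_{i,m}M=\bR\pi_*\bigl(\bL\pi'^*M\otimes\cO(mD)\bigr),\qquad m\in\ZZ.
\]

To compute $\Phi_mM$, let $X_o=\hI$ be the fiber of $X$ over $o$ and let $Z_o=\pi^{-1}X_o$. The map $\pi'$ embeds $Z_o$ in $X$, and the coordinate on $\fg_{-\al}\subset\mathfrak p$ has divisor $X_o+Z_o$. Hence
\begin{equation}\label{kos}
\Phi_mM=\bR\Gamma\bigl(X,\ [\,tx^{-\al}M((m+1)X_o)\longrightarrow M(mX_o)\,]\bigr),
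\end{equation}
where the complex is placed in degrees $-1,0$. In particular, the part of $\Phi_mM$ with weights in a coset $\nu+\ZZ\al$ depends only on the same part of $M$. We also have
\begin{equation}\label{chart}
Z_o\setminus D=\bN_{\{\al\}}\times\hI^{\{\al\}},\qquad \pi(g,y)=\Ad_gy,\qquad\pi'(g,y)=[g\dot s_i,\Ad_{\dot s_i}^{-1}y].
\end{equation}

Over $\al\ne0$ both projections are isomorphisms, so $\Phi_m\cK=\cK$ canonically. For submodules $M,M'\subset\cK$ we write $\Phi_mM=M'$ if $\Phi_mM$ is concentrated in cohomological degree zero and the induced map $\Phi_mM\to\cK$ is an isomorphism onto $M'$. For example, $\Phi_0\CC[\hI]=\CC[\hI]$.

\begin{lem}\label{Phi}
\begin{enumerate}
\item[(a)] $\Phi_m$ commutes with filtered colimits and turns multiplication by $b\in S$ into multiplication by $s_ib$. Moreover, $\Phi_m(x^{s_i\nu}M)\simeq x^\nu\Phi_{m-\bra\bar\nu,\bar\al^\vee\ket}M$.
\item[(b)] $H^k\Phi_mM=0$ for $k>1$. If $M$ has no $\al$-torsion, then also $H^k\Phi_mM=0$ for $k<0$, and the cone of $\Phi_{m-1}M\to\Phi_mM$ is $x^{m\al}(M/\al M)$.
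\item[(c)] If $M,M'\subset\cK$ and $\Phi_mM=M'$, then $\Phi_{-m-1}M'=\al M$.
\item[(d)] Suppose that all the spaces $\bigoplus_{r\in\ZZ}M_{\nu+r\al,k}$ are finite-dimensional and $\ch M=p\cdot\ch\CC[\hI]$. Then the Euler characteristic of $\Phi_mM$ is $(T_{i,m}p)\cdot\ch\CC[\hI]$.
\item[(e)] For $i\neq0$ one has $\bR\Ind\Phi_0M\simeq\bR\Ind M$.
\end{enumerate}
\end{lem}
\begin{proof}
The fibers of $\cO_{\PP^1}(o)$ at $o$ and $s_io$ have characters $x^\al$ and $1$. Together with \eqref{kos} and \eqref{chart} this gives (a).

The kernel of the differential in \eqref{kos} is supported on $\al=0$. Both projections identify $D\cap Z_o$ with the hyperplane $\al=0$ in $X_o$. This gives (b).

The functor $\Phi_0$ is the flop equivalence of \cite{BO} (see also \cite{Ri}), extended by the affine factor $\mathfrak r$. Since $\cO(D)$ is pulled back from $\cO(1,1)$, every $\Phi_m$ is an equivalence. The relative canonical sheaf of $\pi$ is $\cO(D')=\al^{-1}\cO(-D)$, so the right adjoint of $\Phi_m$ is $\al^{-1}\Phi_{-m-1}$. The unit of the adjunction is an isomorphism, and it is the identity over $\al\ne0$. This gives (c).

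The fixed point formula on $\PP^1$, applied to \eqref{kos}, gives the Euler characteristic
\[
\frac{(1-t)x^{m\al}}{1-x^{-\al}}\ch M+\frac{1-tx^{-\al}}{1-x^{\al}}\,s_i\ch M.
\]
Since $s_i$ multiplies $\ch\CC[\hI]$ by $(1-tx^\al)/(1-tx^{-\al})$, we get (d). Finally, derived induction to $\mathbf P$ is $\bR\Gamma(X,-)$, so (e) follows from $\bR\pi'_*\cO_Z=\cO_X$.
\end{proof}

Only finitely many positive roots lie below some element of a given coset $\nu+\ZZ\al$. By Lemma \ref{basic}(a), the finiteness assumption in (d) therefore holds for $M(\mathbf m)$ whenever all $m_\be$ are finite.

\subsection{Wall crossing}
A \emph{real weight of positive level} is a pair $\mu=(\bar\mu,l)$ with $\bar\mu\in P_{\mathbb R}$ and $l>0$. It pairs with affine coroots by
\[
\bra\mu,(\ga+r\delta)^\vee\ket=\bra\bar\mu,\ga^\vee\ket+2rl/(\ga,\ga),
\]
and $s_\be\mu=(\bar\mu-\bra\mu,\be^\vee\ket\bar\be,\,l)$. We call $\mu$ \emph{general} if the $n+1$ numbers $\bra\mu,\al_i^\vee\ket$ are linearly independent over $\QQ$. This property is preserved by $W^a$ and by scaling. For general $\mu$, none of the numbers $\bra\mu,\be^\vee\ket$ with $\be>0$ is zero, and at most one is an integer. Let $\ell(\mu)<\infty$ be the number of negative ones. If $\be>0$ and $\bra\mu,\be^\vee\ket<0$, then $\ell(\mu)-\ell(s_\be\mu)$ is positive and odd. We put
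\[
M(\mu)=M(\mathbf m),\qquad m_\be=\max\bigl(0,\lfloor-\bra\mu,\be^\vee\ket\rfloor\bigr).
\]

\begin{thm}\label{positive}
Let $\mu$ be general.
\begin{enumerate}
\item $M(\mu)$ is free over $S$.
\item If $\bra\mu,\al_i^\vee\ket<0$ and $m=\lfloor-\bra\mu,\al_i^\vee\ket\rfloor$, then $\Phi_{i,m}M(s_i\mu)=M(\mu)$.
\item Let $\be>0$ and $\bra\mu,\be^\vee\ket=-j$ with $j\in\ZZ_{>0}$. Let $M^\circ(\mu)$ be obtained from $M(\mu)$ by lowering $m_\be$ to $j-1$. Then there is an isomorphism of modules
\[
M(\mu)/M^\circ(\mu)\simeq t^dx^{j\be}\bigl(M(s_\be\mu)/\be M(s_\be\mu)\bigr),\qquad 2d+1=\ell(\mu)-\ell(s_\be\mu).
\]
\end{enumerate}
\end{thm}

By Lemma \ref{Phi}(c), part (2) has the following consequence. If $\nu$ is general, $\bra\nu,\al_i^\vee\ket\notin\ZZ$ and $m=\lfloor-\bra\nu,\al_i^\vee\ket\rfloor$, then
\begin{equation}\label{both}
\Phi_{i,m}M(s_i\nu)=\begin{cases}M(\nu),&m\ge0,\\ \al_iM(\nu),&m<0.\end{cases}
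\end{equation}

\begin{proof}
We use induction on $\ell(\mu)$. If $\ell(\mu)=0$, then $M(\mu)=\CC[\hI]$ and there is nothing to prove. Otherwise take any $i$ with $\bra\mu,\al_i^\vee\ket<0$, and put $\al=\al_i$. For real $a>0$ let
\[
\cF(a)=\Phi_{m(a)}M(as_i\mu),\qquad m(a)=\lfloor-a\bra\mu,\al^\vee\ket\rfloor.
\]
These complexes form a direct system, and $\cF(a)=\CC[\hI]$ for small $a$. The system changes at a discrete set of values of $a$. At each of them exactly one positive root $\be$ has $\bra a\mu,\be^\vee\ket=-j\in\ZZ_{<0}$.

\emph{Step 1.} We claim that the cone of the transition map at such a value is the module
\begin{equation}\label{cone}
t^dx^{j\be}\bigl(M(\nu)/\be M(\nu)\bigr),\qquad \nu=s_\be(a\mu),\quad 2d+1=\ell(\mu)-\ell(\nu).
\end{equation}
For $\be=\al$ this is Lemma \ref{Phi}(b). Let $\be\ne\al$ and $\be'=s_i\be$. By part (3) for $as_i\mu$, the cone is
\[
\Phi_{m(a)}\Bigl(t^{d'}x^{j\be'}\bigl(M(s_i\nu)/\be'M(s_i\nu)\bigr)\Bigr),\qquad 2d'+1=\ell(\mu)-1-\ell(s_i\nu).
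\]
By Lemma \ref{Phi}(a), this is the cone of multiplication by $\be$ on $t^{d'}x^{j\be}\Phi_{m'}M(s_i\nu)$, where
\[
m'=m(a)-j\bra\bar\be,\bar\al^\vee\ket=\lfloor-\bra\nu,\al^\vee\ket\rfloor.
\]
Both $\ell(\nu)$ and $\ell(s_i\nu)$ are smaller than $\ell(\mu)$. Also $\bra\nu,\al^\vee\ket\notin\ZZ$, because $\bra\nu,\be^\vee\ket=j$. So \eqref{both} applies by induction. If $m'\ge0$, then $\ell(\nu)=\ell(s_i\nu)+1$ and $d=d'$. If $m'<0$, then $\ell(\nu)=\ell(s_i\nu)-1$ and $d=d'+1$, which accounts for the factor $\al$ in \eqref{both}. The claim follows. Hence every $\cF(a)$ is a module and the transition maps are injective.

\emph{Step 2.} We show that $\cF(a)$ is flat over $S$. Let $\Sigma$ be the set of positive real roots $\be$ with $\bra s_i\mu,\be^\vee\ket<0$; it does not contain $\al$. By Lemma \ref{basic}(b), the union of the $M(as_i\mu)$ is $\CC[\bN_\Sigma\times\hI^\Sigma]$. Since $m(a)\to\infty$, the union $\cF(\infty)$ of the $\cF(a)$ is computed on the chart \eqref{chart}. Thus
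\[
\cF(\infty)\simeq\CC[\bN_{\{\al\}}]\otimes\CC[\bN_\Sigma\times\hI^{\Sigma\cup\{\al\}}],
\]
with the action of $S$ twisted by $s_i$. This is a free $S$-module. The quotient $\cF(\infty)/\cF(a)$ is filtered by the modules \eqref{cone}, which have flat dimension at most $1$ by induction. Therefore $\cF(a)$ is flat.

\emph{Step 3.} We show that $\cF(a)=M(a\mu)$. Being flat, $\cF(a)$ embeds in $\cK$ and is the intersection of its localizations at the height one primes of $S$. It suffices to compare these localizations.

Over $\al\ne0$ a module is determined by its restriction to $\hI^{\{\al\}}$, by Lemma \ref{conj}. By \eqref{chart}, $\Phi_m$ acts on these restrictions as $\Ad_{\dot s_i}$. This automorphism normalizes $\bN_{\{\al\}^c}$, so it carries the conditions defining $M(as_i\mu)$ at $(s_i\be)$ to those defining $M(a\mu)$ at $(\be)$.

At the prime $(\al)$ the module $M(as_i\mu)$ agrees with $\CC[\hI]$. So at this prime $\cF(a)$ consists of the functions on the chart \eqref{chart} with $\val_\al\ge-m(a)$. By Lemma \ref{basic}(b) for $\Sigma=\{\al\}$, the same is true of $M(a\mu)$.

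Now put $a=1$. Step 3 gives (2), and Step 1 then gives (3). The weight spaces of $M(\mu)$ are finitely generated, graded and flat, which gives (1).
\end{proof}

\section{Level zero and nonsymmetric Macdonald polynomials}\label{SecZero}

In this section we let the level tend to zero and identify the characters of the limit modules.

\subsection{Alcoves}
An \emph{alcove} is a component of the complement in $P_{\mathbb R}$ of the hyperplanes $\bra\cdot,\ga^\vee\ket=j$, where $\ga\in\Delta$ and $j\in\ZZ$. For an alcove $A$ and any $\mu\in A$ we put
\[
\Delta_A=\{\ga\in\Delta:\bra\mu,\ga^\vee\ket<0\},\qquad m_\ga(A)=\max\bigl(0,\lfloor-\bra\mu,\ga^\vee\ket\rfloor\bigr),\qquad |A|=\sum_{\ga}m_\ga(A).
\]
The set $\Delta_A$ is a positive system. Let $\rho_A$ be its half sum and $h_A(\ga)=\bra\rho_A,\ga^\vee\ket$. We define
\[
M(A)=M(\mathbf m),\quad m_\be=m_{\bar\be}(A),\qquad\text{and}\qquad p(A)=\ch M(A)/\ch\CC[\hI].
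\]
For $\la\in P$ let $A_\la$ be the alcove containing $\la-\epsilon\rho$ for small $\epsilon>0$.

A \emph{step} $A\to A'$ of type $(\ga,j)$, where $j\ge1$, is a pair of alcoves with a common facet $F$ in the hyperplane $\bra\cdot,\ga^\vee\ket=-j$, such that $A$ lies on the side of the origin. It raises $m_\ga$ from $j-1$ to $j$ and changes nothing else. A generic ray from the origin gives a sequence of steps
\begin{equation}\label{ray}
A^0\to A^1\to A^2\to\cdots,\qquad |A^0|=0,
\end{equation}
along which $m_\ga\to\infty$ for all $\ga\in\Delta_{A^0}$. Every alcove and every step occurs in such a sequence.

\emph{Whenever a step is given, we use the following notation.} We put $C=s_\ga A$ and $C'=s_\ga A'$, so that $C\to C'$ is a step of type $(-\ga,j)$, the \emph{mirror step}. We let $\be$ be the smallest positive root with $\bar\be=\ga$, and we put $\zeta=q^jt^{h_A(\ga)}$.

\begin{prop}\label{zero}
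\begin{enumerate}
\item Let $\mu\in A$ and $m=\lfloor-\bra\mu,\bar\al_i^\vee\ket\rfloor$. Then $\Phi_{i,m}M(s_iA)$ equals $M(A)$ if $m\ge0$ and $\al_iM(A)$ if $m<0$.
\item To each step one can attach a monomial $u=t^dx^{j\be}$, with $d=0$ if $\be$ is simple, so that
\begin{equation}\label{rec}
p(A')=p(A)+\frac{(1-t)u}{1-\zeta}\,p(C).
\end{equation}
The monomial $u'$ of the mirror step satisfies $tuu'=\zeta$.
\item Let $M^1\subset M(A')$ be obtained from $M(A)$ by raising only $m_\be$ to $j$. The ring $\CC[\hI]\otimes_S\Frac(S/\be)$ contains an $\bN$-invariant element $\theta$ of weight $j\be$ and degree $d+j$ such that the images of $\be^jM^1$ and $M(C)$ in this ring satisfy
\[
\be^jM^1=\theta\cdot M(C).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let a general weight of positive level tend to $(\mu,0)$. Each $m_\be$ eventually equals $m_{\bar\be}(A)$. By Lemma \ref{basic}(a), the modules in \eqref{both} stabilize on each coset of $\ZZ\al_i$. This proves (1).

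Put $\be_r=\be+r\delta$. Let $M^r$ be obtained from $M(A)$ by raising $m_{\be_0},\dots,m_{\be_{r-1}}$ to $j$. Then $M^0=M(A)$ and $\bigcup_rM^r=M(A')$. Fix $r\ge0$, and let a general $\mu$ with $\bra\mu,\be_r^\vee\ket=-j$ tend to an interior point of $F$ at level zero. Then $-\bra\mu,\be_{r'}^\vee\ket$ is slightly larger than $j$ for $r'<r$ and slightly smaller for $r'>r$. For each positive root $\be'$ with $\bar\be'=-\ga$, the number $-\bra s_{\be_r}\mu,\be'^\vee\ket$ is slightly smaller than $j$. Hence in each weight the modules $M(\mu)$, $M^\circ(\mu)$, $M(s_{\be_r}\mu)$ stabilize to $M^{r+1}$, $M^r$, $M(C)$.

For $w\in W^a$ put
\[
\ell_A(w)=\#\{\be'\in\Inv(w):\bar\be'\in\Delta_A\}-\#\{\be'\in\Inv(w):\bar\be'\notin\Delta_A\}.
\]
This is the limit of $\ell(\mu)-\ell(w\mu)$. So Theorem \ref{positive}(3) gives
\begin{equation}\label{Mr}
\ch M^{r+1}-\ch M^r=(1-t)\,t^{d_r}x^{j\be_r}\ch M(C),\qquad 2d_r+1=\ell_A(s_{\be_r}).
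\end{equation}
We have $\ell_A(w'w)=\ell_A(w)+\ell_{wA}(w')$, and $\ell_A(\tau_\xi)=\bra2\rho_A,\xi\ket$ by \eqref{invtau}. Since $s_{\be_r}=s_\be\tau_{r\ga^\vee}$, we get $d_r=d_0+rh_A(\ga)$. Summing \eqref{Mr} over $r$ gives \eqref{rec} with $d=d_0$.

The root attached to the mirror step is $\delta-\be$, and $s_{\delta-\be}s_\be=\tau_{\ga^\vee}$. So its exponent $d'$ satisfies $(2d+1)+(2d'+1)=2h_A(\ga)$. This says that $tuu'=\zeta$, and (2) is proved.

For (3) take $r=0$. The maps $f\mapsto\be^jf$ and $f\mapsto f$ embed the two sides of Theorem \ref{positive}(3) in $\CC[\hI]\otimes_S\Frac(S/\be)$, which lies in the fraction field of $\CC[\hI]/\be$. So the isomorphism between them is multiplication by an element $\theta$, the image of $1$. This element is $\bN$-invariant and spans the part of weight $j\be$ and degree $d+j$ in the image of $\be^jM(\mu)$. Hence it stabilizes up to a scalar, and we can pass to the limit in each weight.
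\end{proof}

\subsection{Identifying the characters}
Since $p(A)=1$ for $|A|=0$, the recursion \eqref{rec} shows that $p(A)\in\QQ(q,t)[Q]$. It is a form of the recursion by Cherednik's intertwiners that underlies the Ram--Yip formula \cite{RY}.

\begin{prop}\label{isE}
For all $\la\in P$ one has $x^\la p(A_\la)=E_\la(x,q,t)$.
\end{prop}
\begin{proof}
For $\nu\in P\oplus\ZZ\delta$ and $\ve\in\epsilon W\rho$, put $f(\nu,\ve)=x^\nu p(A)$, where $A$ contains $\bar\nu+\ve$. Suppose that $\bra\ve,\bar\al_i^\vee\ket<0$. Apply $\Phi_{i,-1}$ to $x^\nu M(A)$. By Lemma \ref{Phi}(a),(d) and Proposition \ref{zero}(1),
\begin{equation}\label{Tf}
T_if(\nu,\ve)=\begin{cases}f(s_i\nu,s_i\ve),&\bra\bar\nu,\bar\al_i^\vee\ket>0,\\ t\,f(s_i\nu,s_i\ve),&\bra\bar\nu,\bar\al_i^\vee\ket\le0.\end{cases}
\end{equation}
Let $\xi$ be dominant. By \eqref{invtau}, every root $\be'\in\Inv(\tau_\xi)$ has $\bar\be'\in\Delta_+$. So \eqref{Tf} applies at each letter of a reduced word for $\tau_\xi$, starting from $(\la,-\epsilon\rho)$. Hence $f(\la,-\epsilon\rho)$ is an eigenvector of $T_{\tau_\xi}$ with eigenvalue in $q^{-\bra\la,\xi\ket}t^\ZZ$. By (M1) it is a multiple of $E_\la$.

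It remains to show that $p(A)$ has constant term $1$. We prove by induction on $|A|$ that, for $\mu\in A$ on a generic ray, every $\nu\in Q$ occurring in $p(A)-1$ satisfies $|\mu+\nu|<|\mu|$. Note that if $\nu\ne0$ and $|a\mu+\nu|\le|a\mu|$ for some $0<a<1$, then $|\mu+\nu|<|\mu|$.

Let $\mu\in A'$, and let the ray enter $A'$ from $A$ at the point $a\mu\in F$. The terms of $p(A)-1$ satisfy the inequality by induction. Since $a\mu+j\ga=as_\ga\mu$, induction also gives $|a\mu+j\ga+\nu'|<|a\mu|$ for every $\nu'$ occurring in $p(C)-1$. So every $\nu$ occurring in $x^{j\ga}p(C)$ is nonzero and satisfies $|a\mu+\nu|\le|a\mu|$. Now apply \eqref{rec}.
\end{proof}

\section{Iwahori modules free over the eigenvalues}\label{SecE}

We now restrict to $\delta=0$ and adjoin the eigenvalues of an element of $\cI$. This produces the modules of Theorem \ref{C}.

\subsection{The modules}
Let $\oK=\cK/\delta\cK$. This is $\CC[\cI]$ with the roots of $\fg$ inverted. By Lemma \ref{conj}, an element $y\in\cI$ on which these roots are invertible is $\bN$-conjugate to a unique $\eta(y)\in\fh[[z]]$. The map $\eta$ embeds $\cR$ in $\oK$ as a subring of $\bI$-invariant functions.

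For $\ga\in\Delta$ put $\cI_\ga=\cI\cap\fg_\ga[[z]]$ and
\[
\psi_\ga:\bN\times\fh[[z]]\times\cI_\ga\to\cI,\qquad (g,\eta,y)\mapsto\Ad_g(\eta+y).
\]
For $f\in\oK$ let $\ord_\ga f$ be the order of vanishing of $\psi_\ga^*f$ along $\ga=0$. The valuations $\ord_\ga$ and $\ord_{-\ga}$ are different.

\begin{dfn}
For an alcove $A$ and a weight $\la\in P$ we put
\[
\bE(A)=\{f\in\oK:\ \ord_\ga f\ge-m_\ga(A)\text{ for all }\ga\in\Delta\},\qquad \bE_\la=x^\la\bE(A_\la).
\]
\end{dfn}

These modules are stable under $\cR$. Let $\Sigma$ be the set of positive real roots $\be$ with $\bar\be\in\Delta_A$, and put $\cW_A=\CC[\bN_\Sigma\times\cI^\Sigma]$. This is a polynomial ring over $\cR$, and $\cW_A\subset\oK$ by Lemma \ref{conj}.

\begin{lem}\label{Wak}
One has $\cW_A=\{f\in\oK:\ord_\ga f\ge0\text{ for all }\ga\notin\Delta_A\}$. Consequently $\cW_A=\bigcup_r\bE(A^r)$ for any sequence \eqref{ray} containing $A$.
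\end{lem}
\begin{proof}
A function $f\in\oK$ lies in $\cW_A$ if and only if its pullback to $\bN\times\cI^\Sigma$ has no pole along $\ga=0$ for each $\ga\notin\Delta_A$. For such $\ga$, the map $\psi_\ga$ factors through $\bN\times\cI^\Sigma\to\cI$. Conversely, after inverting the roots other than $\pm\ga$, the latter map factors through $\psi_\ga$ by Lemma \ref{conj}.
\end{proof}

We define
\begin{equation}\label{c}
c(A)=\prod_{\ga\in\Delta_A}\ \prod_{j>m_\ga(A)}\frac{1-q^jt^{h_A(\ga)+1}}{1-q^jt^{h_A(\ga)}},\qquad c_\la=c(A_\la).
\end{equation}
Then $c(wA)=c(A)$ for $w\in W$, and $c(A')=c(A)\frac{1-\zeta}{1-t\zeta}$ for a step. The expected character of $\bE(A)$ is
\[
\Xi(A)=c(A)\,p(A)\,\ch\CC[\cI].
\]

\begin{lem}\label{Xi}
For every step one has $\Xi(A')-\Xi(A)=u\,(\Xi(C)-t\,\Xi(C'))$. Along a sequence \eqref{ray}, the series $\Xi(A^r)$ tend to $\ch\cW_{A^0}$ coefficientwise.
\end{lem}
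\begin{proof}
Apply \eqref{rec} to the step and to its mirror, and use $tuu'=\zeta$. Both sides are then equal to
\[
c(A)\,\frac{(1-t)\bigl(u\,p(C)-\zeta\,p(A)\bigr)}{1-t\zeta}\,\ch\CC[\cI].
\]
Along a ray $c(A^r)\to1$, and $(1-t)\ch M(A^r)\to\ch\cW_{A^0}$ by Lemma \ref{basic}(b).
\end{proof}

Let $\bE'(A)$ be the $\cR$-span of the image of $M(A)$ in $\oK$. We will bound $\ch\bE'(A)$ from below and $\ch\bE(A)$ from above.

\subsection{The alcoves at the origin}
Let $I_1,\dots,I_n$ be homogeneous generators of $\CC[\fg]^G$. Let $I_{k,m}\in\CC[\cI]$ be the coefficient of $z^m$ in $I_k(y)$. Let $\cA$ be the algebra generated by $\al_1,\dots,\al_n$ and the $I_{k,m}$ with $m\ge1$. Since $I_k(y)=I_k(\eta(y))$, we have $\cA\subset\cR$. The first assertion of the next lemma is the Iwahori version of the theorem of Eisenbud and Frenkel \cite{EF} (cf.\ \cite{FG}). We include a proof.

\begin{lem}\label{start}
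$\CC[\cI]$ is free over $\cA$. If $|A|=0$, then $\bE'(A)\simeq\CC[\cI]\otimes_\cA\cR$ and $\ch\bE'(A)=\Xi(A)$.
\end{lem}
\begin{proof}
We show that the generators of $\cA$ form a regular sequence. Let $\cN$ be the nilpotent cone and $\pi_m:J_m\cN\to\cN$ its scheme of $m$-jets. In $\cI/z^{m+1}\fg[[z]]$, the zero set of the first $n(m+1)$ generators is $\pi_m^{-1}(\fn)$. So we need the bound
\begin{equation}\label{dim}
\dim\pi_m^{-1}(\fn)\le\dim\fn+m\dim\cN.
\end{equation}
The variety $\cN$ is a normal complete intersection. By \cite[Theorem 3.1 and Corollary 3.2]{EM}, if its minimal log discrepancy along a proper closed subset $Y$ is at least $e\ge0$, then $\dim\pi_m^{-1}(Y)\le(m+1)\dim\cN-e$.

Let $O\subset\cN$ be an orbit of codimension $2e>0$. The Springer resolution is crepant and semismall, so the minimal log discrepancy along $\overline O$ is at least $e$. Hence the fibers of $\pi_m$ over $O$ have dimension at most $m\dim\cN+e$. This also holds for the open orbit, where $e=0$. Semismallness gives $\dim(O\cap\fn)\le\dim\fn-e$, and \eqref{dim} follows.

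Thus $\cA$ is a polynomial ring and $\CC[\cI]$ is free over it. So $\CC[\cI]\otimes_\cA\cR$ is free over $\cR$. The rings $\cA$ and $\cR$ agree after inverting the roots, because $\fh\to\fh/W$ is \'etale on the regular locus. Hence $\CC[\cI]\otimes_\cA\cR$ embeds in $\oK$, with image $\bE'(A)$. Its character is
\[
\ch\CC[\cI]\prod_{m\ge1}\prod_{k=1}^n\frac{1-q^mt^{\deg I_k}}{1-q^mt}.
\]
The product equals $c(A)$, since the numbers of positive coroots of each height form the partition dual to the exponents.
\end{proof}

\subsection{A computation in rank one}
Fix $\ga\in\Delta$, and let $\be=\ga+r_0\delta$ be the smallest positive root with $\bar\be=\ga$. Choose root vectors $\se\in\fg_\ga z^{r_0}$ and $\ssf\in\fg_{-\ga}z^{-r_0}$ with $[\se,\ssf]=\ga^\vee$. Then $\cI_\ga=\CC[[z]]\se$ and $\cI_{-\ga}=z\CC[[z]]\ssf$.

Let $\Lambda$ be the coordinate ring of the scheme of triples $(g,\hat\eta,\phi)$, where $g\in\bN$, $\hat\eta=\delta\partial+\eta\in\CC\partial\oplus\fh[[z]]$, and $\phi\in\CC[[z]]^\times$. It is a polynomial ring over $S$ with the variable $\phi(0)$ inverted. The group $\bN$ acts on $g$ from the left, the torus conjugates $g$, $\hat\eta$ and $\phi\se$, and the grading scales $\hat\eta$ and $\phi$.

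The ring $\overline\Lambda=\Lambda/(\be,\delta)$ is a domain. For $f\in\oK$ with $\ord_\ga f\ge-j$, let $\sigma_j(f)\in\overline\Lambda$ be the class of $\ga^jf(\Ad_g(\eta+\phi\se))$. The map $\sigma_j$ is equivariant and $\cR$-linear, and $\sigma_j(f)=0$ exactly when $\ord_\ga f>-j$.

\begin{prop}\label{rankone}
\begin{enumerate}
\item $\bE'(A)\subset\bE(A)$ for every alcove $A$.
\item Consider a step of type $(\ga,j)$. There are a graded equivariant automorphism $\iota$ of $\overline\Lambda$, acting on the image of $\cR$ as $s_\ga$, and a nonzero $\bN$-invariant $\vartheta\in\overline\Lambda$ of weight $j\be$ and degree $d+j$, such that
\[
\sigma_j(\bE'(A'))\supset\vartheta\cdot\iota\,\sigma_0(\bE'(C)).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Introduce the power series
\[
a=\ga(\eta)+r_0\delta,\qquad v=a/\phi,\qquad b=\delta\,z\,dv/dz.
\]
Then $a(0)=\be$ and $b(0)=0$. We consider two maps to $\hI$:
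\[
\psi(g,\hat\eta,\phi)=\Ad_g(\hat\eta+\phi\se),\qquad \psi'(g,\hat\eta,\phi)=\Ad_g(\hat\eta+\phi\se+b\ssf).
\]
Both restrict to $\psi_\ga$ at $\delta=0$. For any series $w$ we have $[\hat\eta,w\se]=(aw+\delta\,\partial w)\se$ and $[\hat\eta,w\ssf]=(-aw+\delta\,\partial w)\ssf$. These formulas give
\begin{align}
\Ad_{\exp(v\ssf)}(\hat\eta+\phi\se+b\ssf)&=\hat\eta-a\ga^\vee+\phi\se,\label{id1}\\
\Ad_{\exp(v^{-1}\se)}(\hat\eta+\phi\se+b\ssf)&=\hat\eta+v^{-1}b\ga^\vee+b\ssf\qquad(\be\ne0).\label{id2}
\end{align}

We claim that the following holds for $f\in M(\mathbf m)$ with $m_\be$ finite.
\begin{itemize}
\item[(i)] If $\mathbf m$ vanishes on $\ga+\ZZ\delta$, then $\psi^*f\in\Lambda$.
\item[(ii)] If $\mathbf m$ vanishes on $-\ga+\ZZ\delta$, then $\be^{m_\be}\psi'^*f\in\Lambda$.
\end{itemize}
It suffices to check this in $\Lambda\otimes_SS_{(\be')}$ for each positive real root $\be'$. All other positive roots are invertible in this ring. If $m_{\be'}=0$, or if $\be'=\be$ in (ii), the bound on $\val_{\be'}f$ is enough. In the remaining cases of (i), the element $\hat\eta+\phi\se$ lies in the subalgebra $\CC\partial+\fh[[z]]+\cI_\ga$, which does not contain $\fg_{\be'}$. In the remaining cases of (ii), formula \eqref{id2} conjugates our element into $\CC\partial+\fh[[z]]+\cI_{-\ga}$, which does not contain $\fg_{\be'}$. In both situations Lemma \ref{conj} conjugates it into $\hh$. So the localized map factors through $\kappa$, and $\kappa^*f$ is regular. This proves the claim.

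For any alcove, one of $m_\ga(A)$ and $m_{-\ga}(A)$ is zero. Setting $\delta=0$ in (i) or (ii), we see that the image of $M(A)$ satisfies $\ord_\ga\ge-m_\ga(A)$. Since $\ga$ was arbitrary, (1) follows.

On the hyperplane $\be=0$ we have $v(0)=0$, so $\exp(v\ssf)\in\bN$. The substitution
\[
(g,\hat\eta,\phi)\mapsto(g\exp(-v\ssf),\ \hat\eta-a\ga^\vee,\ \phi)
\]
defines a graded equivariant $S$-linear involution $\iota$ of $\Lambda/\be$. At $\delta=0$ it sends $\eta$ to $s_\ga\eta$. By \eqref{id1} we have $\psi'^*=\iota\,\psi^*$ modulo $\be$.

Now apply $\psi'^*$ to the equality $\be^jM^1=\theta\cdot M(C)$ of Proposition \ref{zero}(3). By (ii), the pullback of $\be^jM^1$ lies in $\Lambda/\be$; in particular $\psi'^*\theta$ does. By (i), so does $\psi^*M(C)$. We may therefore set $\delta=0$, and we obtain
\[
\sigma_j(M^1)=\vartheta\cdot\iota\,\sigma_0(M(C)),
\]
where $\vartheta$ is the class of $\psi'^*\theta$. Taking $\cR$-spans gives the inclusion in (2).

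It remains to prove that $\vartheta\ne0$, that is, $\sigma_j(M^1)\neq0$. Let $\Sigma$ be the set of positive roots outside $\ZZ\ga+\ZZ\delta$. After inverting $\Sigma$ we have $\hI=\bN_\Sigma\times\hI^\Sigma$. Let $f_1$ be the coefficient of $\se$ in the second factor. The root $\be$ is not a sum of two roots from $\Sigma^c$. Writing $\bN=\bN_\Sigma\bN_{\Sigma^c}$, we see that $f_1(\Ad_gy)-f_1(y)$ is a regular function on $\bN\times\hI^\Sigma$ divisible by $\be$. In particular $\kappa^*(f_1/\be)$ is regular. So $f_2\,(f_1/\be)^j\in M^1$ for some product $f_2$ of roots from $\Sigma$. Its image under $\sigma_j$ is $f_2\,\phi(0)^j$, which is nonzero in $\overline\Lambda$.
\end{proof}

\subsection{Characters and freeness}
For a step of type $(\ga,j)$ put
\[
L(A)=\bE(A)/\ga\bE(A'),\qquad L(C)=\bE(C)/\ga\bE(C').
\]
Directly from the definitions,
\begin{equation}\label{ker}
\sigma_j(\bE(A'))\simeq t^j\bigl(\bE(A')/\bE(A)\bigr),\qquad \sigma_0(\bE(C))\simeq L(C).
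\end{equation}

\begin{thm}\label{Main}
For every alcove $A$, the module $\bE(A)$ equals $\bE'(A)$, has character $\Xi(A)$, and is free over $\cR$. For every step there is an exact sequence of graded $\widehat\bI$-representations
\begin{equation}\label{ses}
0\to\bE(A)\to\bE(A')\to u\,L(C)\to0,
\end{equation}
in which the surjection is $s_\ga$-semilinear over $\cR$.
\end{thm}
\begin{proof}
We prove the first two assertions in weight $\nu\in Q^a_+$, for all alcoves at once, by induction on $\nu$. We write $\ch_\nu$ and $\Xi_\nu$ for coefficients of $x^\nu$. These are power series in $t$, and inequalities between them are understood coefficientwise.

Consider a step. Since $\nu-j\be<\nu$, the inductive hypothesis and \eqref{ker} give
\[
\ch_{\nu-j\be}\,\sigma_0(\bE'(C))=\Xi_{\nu-j\be}(C)-t\,\Xi_{\nu-j\be}(C').
\]
The map $\sigma_j$ vanishes on $\bE(A)$, and multiplication by $\vartheta$ is injective. So Proposition \ref{rankone} and Lemma \ref{Xi} give
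\begin{align*}
\ch_\nu\bE'(A')-\ch_\nu\bE'(A)&\ge\Xi_\nu(A')-\Xi_\nu(A),\\
\ch_\nu\bE(A')-\ch_\nu\bE(A)&\ge\Xi_\nu(A')-\Xi_\nu(A).
\end{align*}
Include a given alcove $A$ in a sequence \eqref{ray}. Sum the first inequality from $A^0$ to $A$ and use Lemma \ref{start}. Sum the second from $A$ to infinity and use Lemmas \ref{Wak} and \ref{Xi}. We obtain
\[
\Xi_\nu(A)\le\ch_\nu\bE'(A)\le\ch_\nu\bE(A)\le\Xi_\nu(A),
\]
which completes the induction. The inclusion in Proposition \ref{rankone}(2) is therefore an equality. Together with \eqref{ker} this gives \eqref{ses}.

For freeness it suffices to prove that $\Tor^\cR_k(\bE(A),\CC)_\nu=0$ for all $k\ge1$, all $A$ and all $\nu$. We again use induction on $\nu$. By the inductive hypothesis and the definition of $L(C)$, the group $\Tor^\cR_{k+1}(L(C),\CC)$ vanishes in weight $\nu-j\be$. By \eqref{ses}, the map
\[
\Tor^\cR_k(\bE(A),\CC)_\nu\to\Tor^\cR_k(\bE(A'),\CC)_\nu
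\]
is then injective for every step. Passing to the limit along a ray, we embed $\Tor^\cR_k(\bE(A),\CC)_\nu$ in $\Tor^\cR_k(\cW_A,\CC)=0$.
\end{proof}

\begin{cor}\label{Nonsym}
Theorem \ref{C} holds.
\end{cor}
\begin{proof}
Formula \eqref{Ela} follows from Theorem \ref{Main}, Proposition \ref{isE} and \eqref{chI}. The part of $\bE(A_\la)$ of degree zero lies in $\CC[\bN/\bN_{\Sigma^c}]\subset\cW_{A_\la}$, so its only $\bN$-invariants are the constants. Hence the dual of the degree zero part of $\bE_\la$ is cyclic, with a generator of $\fh$-weight $\la$ and with character $E_\la(x,q,0)$. By the triangularity of $E_\la$, it is a quotient of $\overline\Delta_\la$. The two characters agree by \cite[Theorem B]{FKMO}.
\end{proof}

\section{Borel--Weil theorem and positivity}\label{SecSym}

In this section we induce the modules $\bE(A)$ to $G[[z]]$ and prove Theorems \ref{A} and \ref{B}.

\subsection{A vanishing theorem}
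\begin{lem}\label{refl}
Let $i\neq0$, $\nu\in P$, $\mu\in A$, and suppose that $0<\bra\nu-\mu,\al_i^\vee\ket<1$. Then
\[
\bR\Ind\bigl(x^{s_i\nu}\bE(s_iA)\bigr)\simeq t^e\,\bR\Ind\bigl(x^\nu\bE(A)\bigr),
\]
where $e=0$ if $\bra\mu,\al_i^\vee\ket<0$ and $e=1$ otherwise.
\end{lem}
\begin{proof}
Put $m=-\bra\nu,\al_i^\vee\ket=\lfloor-\bra\mu,\al_i^\vee\ket\rfloor$. By Lemma \ref{Phi}(a),(e), it suffices to show that $\Phi_{m}\bE(s_iA)\simeq\al_i^e\bE(A)$.

By Theorem \ref{Main}, $\bE(s_iA)$ is a quotient of a direct sum of shifts of $M(s_iA)$. The functor $H^1\Phi_m$ is right exact, and it vanishes on $M(s_iA)$ by Proposition \ref{zero}(1). By Lemma \ref{Phi}(b), $\Phi_m\bE(s_iA)$ is thus a module. Since $c(s_iA)=c(A)$, Lemma \ref{Phi}(d) shows that its character is $t^e\,\Xi(A)$.

The image of $\Phi_m\bE(s_iA)$ in $\Phi_m\oK=\oK$ contains the image of $\al_i^eM(A)$. It is stable under $\cR$, because $\Phi_m$ turns multiplication by $f\in\cR$ into multiplication by $s_if$; see \eqref{chart}. So it contains $\al_i^e\bE'(A)=\al_i^e\bE(A)$. Comparing characters finishes the proof.
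\end{proof}

We call a representation of $\bI$ \emph{acyclic} if $\bR^k\Ind$ vanishes on it for all $k>0$.

\begin{prop}\label{van}
If $\nu\in P$ and the alcove $\nu-A$ lies in the dominant chamber, then $x^\nu\bE(A)$ is acyclic.
\end{prop}
\begin{proof}
We use induction on $|A|$. If $|A|=0$, then $\nu$ is dominant. By Broer's theorem \cite{Br}, $\cO(\nu)$ has no higher cohomology on $T^*(G/B)$. As a $B$-module, $\CC[\cI]$ is the tensor product of a $G$-module with $\CC[\fb]$, and $\CC[\fb]$ is filtered by copies of $\CC[\fn]$. So $x^\nu\CC[\cI]$ is acyclic. By Lemma \ref{start}, $\bE(A)$ has a left resolution by direct sums of copies of $\CC[\cI]$. Since $\Ind$ has finite cohomological dimension, $x^\nu\bE(A)$ is acyclic.

Suppose the statement is known for $|A|<N$. Then it also holds for $|A|<N$ when $\nu-A$ merely has a facet in the closed dominant chamber. Indeed, if such an alcove is not dominant, the facet lies in a simple wall and Lemma \ref{refl} applies.

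Let $|A'|=N$ with $\nu-A'$ dominant, and choose a step $A\to A'$. Since $s_\ga F=F+j\ga$, both $\nu-A$ and $\nu+j\ga-C$ have the facet $\nu-F$. So $x^\nu\bE(A)$ and $x^{\nu+j\ga}\bE(C)$ are acyclic, and so are their quotients by $\ga$. Put $L_1=x^\nu L(A)$ and $L_2=x^{\nu+j\ga}L(C)$. Up to shifts by $q$ and $t$, the sequences \eqref{ses} for the step and its mirror give exact sequences
\[
0\to L_2\to x^\nu\bigl(\bE(A)/\ga\bE(A)\bigr)\to L_1\to0,\qquad
0\to L_1\to x^{\nu+j\ga}\bigl(\bE(C)/\ga\bE(C)\bigr)\to L_2\to0.
\]
Hence $\bR^k\Ind L_2\simeq\bR^{k+1}\Ind L_1\simeq\bR^{k+2}\Ind L_2$ for $k\ge1$. These groups vanish for large $k$, so $L_2$ is acyclic. By \eqref{ses}, $x^\nu\bE(A')$ is acyclic.
\end{proof}

\subsection{Sections on the arc space}
Let $\la$ be dominant. Explicitly, $\bM_\la$ is the space of regular functions $\Psi$ on $G[[z]]\times\fb[[z]]$ such that
\[
\Psi(gb,y)=\la(b(0))\,\Psi(g,\Ad_by)\qquad(b\in B[[z]]).
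\]
Let $A^+$ be the alcove containing $\la+\epsilon\rho$. Then $\Delta_{A^+}=-\Delta_+$, and $m_{-\al}(A^+)=\bra\la,\al^\vee\ket$ for $\al\in\Delta_+$.

\begin{lem}\label{sections}
One has $\bM_\la=\Ind(x^\la\bE(A^+))$.
\end{lem}
\begin{proof}
The ring $\cW_{A^+}$ is the ring of functions on $\bI\times^{B[[z]]}\fb[[z]]$. So $\bM_\la=\Ind(x^\la\cW_{A^+})$ by induction in stages. The evaluation map sends $\Psi$ to the function $f\in\cW_{A^+}$ with $f(\Ad_gy)=\Psi(g,y)$ for $g\in\bN$. It suffices to show that $\ord_{-\al}f\ge-\bra\la,\al^\vee\ket$ for all $\Psi$ and all $\al\in\Delta_+$.

We compute in the subgroup $SL_2$ of the root $\al$. Let $e_{-\al}$ be its lower triangular generator, and put $a=\al(\eta)$. For $\phi\in z\CC[[z]]$ we have
\[
f\bigl(\Ad_g(\eta+\phi e_{-\al})\bigr)=\Psi\bigl(g\exp(a^{-1}\phi e_{-\al}),\eta\bigr).
\]
The right side makes sense for all $\phi\in\CC[[z]]$, and it is regular where $a(0)\ne0$. If also $\phi(0)\ne0$, then
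\[
\begin{pmatrix}1&0\\ \phi/a&1\end{pmatrix}=g'b,\qquad
g'=\begin{pmatrix}a&-\phi^{-1}\\ \phi&0\end{pmatrix},\quad
b=\begin{pmatrix}a^{-1}&\phi^{-1}\\0&a\end{pmatrix}.
\]
Therefore
\[
a(0)^{\bra\la,\al^\vee\ket}\,\Psi\bigl(g\exp(a^{-1}\phi e_{-\al}),\eta\bigr)=\Psi\bigl(gg',\Ad_{g'}^{-1}(\eta+\phi e_{-\al})\bigr).
\]
The left side is regular where $a(0)\neq0$, and the right side is regular where $\phi(0)\neq0$. So this function is regular everywhere. Restricting it to $\phi(0)=0$ gives the required bound.
\end{proof}

\begin{thm}\label{BW}
The module $\bM_\la$ is free over $\cR$, and $\ch\bM_\la=\cH_\la\cdot\ch\cR$.
\end{thm}
\begin{proof}
Apply Lemma \ref{refl} along a reduced word for the longest element $w_0$, to the pairs $(w\la,wA^+)$. Each time $e=0$, and $w_0A^+=A_{w_0\la}$. Hence
\[
\bR\Ind(x^\la\bE(A^+))\simeq\bR\Ind\bE_{w_0\la}.
\]
The alcove $w_0\la-A_{w_0\la}$ contains $\epsilon\rho$. By Proposition \ref{van} and Lemma \ref{sections}, this complex is $\bM_\la$ placed in degree zero.

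Compute the left side by the \v Cech complex of a finite covering of $G/B$ by translates of the big cell. Its terms are free over $\cR$ by Theorem \ref{Main}. Thus $\bM_\la$ has a finite right resolution by flat modules, so it is flat. Being nonnegatively graded, it is free.

We have $\ch\CC[\cI]=\ch\CC[\fg[[z]]]\prod_{\al\in\Delta_+}(1-tx^{-\al})$. So the fixed point formula on $G/B$ gives
\[
\ch\bM_\la=c_{w_0\la}\,\Sym_t(E_{w_0\la})\,\ch\CC[\fg[[z]]].
\]
We claim that $c_\nu\Sym_tE_\nu$ depends only on the orbit $W\nu$. Let $i\ne0$ and $j=\bra\nu,\al_i^\vee\ket>0$. Then $s_iA_\nu\to A_{s_i\nu}$ is a step of type $(\al_i,j)$, with $C=A_\nu$ and $u=x^{j\al_i}$. By \eqref{rec}, \eqref{Tf} and \eqref{c},
\[
E_{s_i\nu}=\Bigl(T_i+\frac{1-t}{1-\zeta}\Bigr)E_\nu,\qquad c_{s_i\nu}=\frac{1-\zeta}{1-t\zeta}\,c_\nu.
\]
The claim follows, since $\Sym_tT_i=t\Sym_t$ and $t+\frac{1-t}{1-\zeta}=\frac{1-t\zeta}{1-\zeta}$. By (M2) we obtain
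\[
\ch\bM_\la=c_\la\,W_\la(t)\,P_\la\cdot\frac{\ch\cR}{\prod_{\al\in\Delta}(tx^\al;q)_\infty}.
\]
To compute $c_\la$, move $A_\la$ into the dominant chamber by the stabilizer of $\la$. This gives
\[
c_\la=\prod_{\al\in\Delta_+}\ \prod_{j\ge\max(1,\bra\la,\al^\vee\ket)}\frac{1-q^jt^{\bra\rho,\al^\vee\ket+1}}{1-q^jt^{\bra\rho,\al^\vee\ket}}.
\]
The factor $W_\la(t)$ supplies the terms with $j=0$. So $c_\la W_\la(t)$ is the first product in \eqref{Hla}.
\end{proof}

\subsection{Kostka series}
\begin{cor}\label{Pos}
Theorem \ref{B} holds.
\end{cor}
\begin{proof}
By Theorem \ref{BW}, $K_{\mu\la}(q,t)$ is the bigraded multiplicity of the irreducible $G$-module $H^0(G/B,\cO(\mu))$ in $\bM_\la\otimes_\cR\CC$. So its coefficients are nonnegative integers. Fix a power of $q$. By Frobenius reciprocity, the corresponding multiplicity space of $\bM_\la$ embeds in a weight space of $x^\la\cW_{A^+}$. It is therefore finitely generated over $\CC[\fh]$, and its image in the fiber is finite-dimensional. Hence $K_{\mu\la}\in\ZZ_{\ge0}[t][[q]]$.

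At $q=0$ the polynomial $P_\la$ is the Hall--Littlewood polynomial $\Sym_t(x^\la)/W_\la(t)$. So
\[
\cH_\la(x,0,t)=\sum_{w\in W}w\Bigl(\frac{x^\la}{\prod_{\al\in\Delta_+}(1-tx^\al)(1-x^{-\al})}\Bigr),
\]
which is the generating function of Lusztig's polynomials \cite{L,Bry}. At $t=0$ we get $P_\la(x,q,0)$, the character of the local Weyl module \cite{CI}. At $t=q$ we have $P_\la=\chi_\la$, and
\[
\cH_\la(x,q,q)=\frac{\chi_\la}{\prod_{\al\in\Delta_+}(1-q^{\bra\la+\rho,\al^\vee\ket})\prod_{\al\in\Delta}(qx^\al;q)_\infty}.
\]
This is the character of the irreducible module of critical level, by the theorem of Arakawa and Frenkel--Gaitsgory; see \cite[Theorem 1]{Ar}.
\end{proof}

\begin{example}
Let $G=SL(2)$. Identify $P$ with $\ZZ$, so that $x^\al=x^2$. The recursion \eqref{rec} gives
\[
p(A_{-1})=1+\frac{(1-t)x^2}{1-qt},\qquad p(A_2)=1+\frac{(1-t)qx^{-2}}{1-qt},\qquad
p(A_{-2})=p(A_{-1})+\frac{(1-t)x^4}{1-q^2t}\,p(A_2).
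\]
Proposition \ref{isE} then recovers the known polynomial
\[
E_{-2}=x^{-2}+\frac{(1-t)(1+q)}{1-q^2t}+\frac{1-t}{1-q^2t}\,x^2.
\]
In the symmetric case $P_2=\chi_2+\frac{q-t}{1-qt}$, whose expansion has infinitely many coefficients of each sign. The signs cancel in
\[
\cH_2=\frac{(q^2t^2;q)_\infty}{(q^2t;q)_\infty}\cdot\frac{P_2}{(tx^2;q)_\infty(tx^{-2};q)_\infty}
=\sum_{k\ge0}t^k\chi_{2k+2}+q\sum_{k\ge0}t^k\bigl(\chi_{2k}+t\chi_{2k+4}\bigr)+O(q^2).
\]
At $t=0$ this is $\chi_2+q$, the character of the four-dimensional local Weyl module.
\end{example}

\end{document}
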